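\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\pdeg}{\mathrm{pdeg}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\E}{\mathbf{E}}

\title{On the Probabilistic Degree of a Boolean Function\\ in Different Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gopalan, Lovett and Shpilka (CC 2010) showed that a Boolean function depending on all of its $n$ variables can have degree $o(\log n)$ in at most one characteristic. The degree over a finite field is also never larger than the degree over the reals. Constraints of the same kind hold for the \emph{probabilistic degree} of symmetric functions (Srinivasan, Tripathi and Venkitesh (FSTTCS 2019)).

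We show that for general total functions, probabilistic degrees in different characteristics are independent of one another. For every prime $p$ and every $\varepsilon>0$, we give an explicit function whose probabilistic degree is $O(\log n)$ over the reals, constant in each positive characteristic other than $p$, and at least $n^{1/2-\varepsilon}$ in characteristic $p$. More generally, for an arbitrary set of characteristics, some family of functions has polylogarithmic probabilistic degree in that set and probabilistic degree at least $n^{1/2-o(1)}$ outside it.

It follows that $\AC^0[2]\cap\AC^0[3]\not\subseteq\AC^0[5]$, and that a function can lie in $\AC^0[\ell]$ for every modulus $\ell$ while requiring $\AC^0$ circuits of exponential size. The main step is a composition theorem for Smolensky's dimension argument whose error bound does not deteriorate with the number of compositions.
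\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Many circuit lower bounds, pseudorandom generators and algorithms begin by replacing a Boolean function with a low-degree polynomial~\cite{Razborov,Smo87,Braverman,AW}. The first decision in such an argument is the choice of field. Parity, for instance, is linear over $\F_2$ and has degree $n$ in every other characteristic. So one characteristic can be much better than all the rest. We would like to know which other patterns occur.

\begin{question}\label{qn:main}
If a Boolean function has low degree in some characteristics, what follows about its degree in the others?
\end{question}

For exact representations $f:\{0,1\}^n\to\{0,1\}$, two strong constraints are known.
\begin{enumerate}
\item The real multilinear polynomial of $f$ has integer coefficients, so it can be reduced modulo any prime. Low degree over the reals therefore implies low degree over every field.
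\item Gopalan, Lovett and Shpilka~\cite{GLS} proved that if $f$ depends on all its variables and has degree $o(\log n)$ modulo one prime, then it has degree $n^{1-o(1)}$ modulo any other fixed prime $\ell$. They also showed that such an $f$ is not in $\AC^0[\ell]$.
\end{enumerate}

Applications to circuits usually call for a randomized representation, which goes back to Razborov~\cite{Razborov}. This is the setting in which we study Question~\ref{qn:main}.

\begin{definition}[Probabilistic degree]
Let $\F$ be a field. A finitely supported random polynomial $\bm P\in\F[x_1,\ldots,x_n]$ \emph{computes $f$ with error $\delta$} if $\Pr[\bm P(a)\neq f(a)]\le\delta$ for every $a\in\{0,1\}^n$. We write $\pdeg^\F_\delta(f)$ for the least $d$ such that some $\bm P$ supported on polynomials of degree at most $d$ does so. The subscript is dropped when $\delta=1/3$.
\end{definition}

The known results on probabilistic degree resemble those on exact degree. The standard real constructions, for $\AC^0$~\cite{BRS,Tarui} and for symmetric functions~\cite{AW}, have integer coefficients and work over all fields at once. Following Lu~\cite{Lu}, Srinivasan, Tripathi and Venkitesh~\cite{STV} determined the probabilistic degree of every symmetric function up to polylogarithmic factors (see also~\cite{Sri}). Their bounds show that if a symmetric function has polylogarithmic probabilistic degree over the reals, or in two different positive characteristics, then it does so in every fixed characteristic.

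We know of one example that points the other way. Srinivasan and Venkitesh~\cite{SV} constructed a function that depends on $n$ variables and has real probabilistic degree $(\log n)^{1/2+o(1)}$. Their polynomial decodes a Hadamard codeword, and in doing so it divides by a power of two. Over $\F_2$ the encoding is linear, so a counting argument shows that the same function needs degree $\Omega(\log n)$. This is a quadratic gap, between two quantities that are both at most logarithmic.

One reason to ask whether much larger gaps exist comes from circuit complexity. Low probabilistic degree over the reals is a property that $\AC^0$ has and $\AC^0[p]$ lacks, and understanding this contrast is one of the aims stated in~\cite{SV}. One might hope that the property nearly characterizes $\AC^0$. One might also expect that a function which can be computed with $\MOD_2$ gates, and separately with $\MOD_3$ gates, does not need modular gates at all. We show that both expectations are false.

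Throughout, our functions are \emph{total}. For promise problems, dependence on the characteristic is well known. Distinguishing Hamming weight $k$ from Hamming weight $k+q$ is a linear problem over the reals, while Heged\H{u}s's lemma~\cite{Hegedus} and its robust version~\cite{Sri} show that it can be hard in characteristic $p$ when $q$ is a power of $p$. In that example, however, checking the promise is hard over the reals as well.

\subsection{Results}

Our two main theorems let us prescribe either the hard characteristics or the easy ones. We call a family of functions $f_n:\{0,1\}^n\to\{0,1\}$ \emph{explicit} if it is computable in polynomial time.

\begin{theorem}\label{thm:hard}
Let $H$ be a finite set of primes and let $\varepsilon>0$. There is an explicit family $(f_n)$ such that the following hold for all large enough $n$.
\begin{enumerate}
\item If the characteristic of $\F$ lies in $H$, then $\pdeg^\F(f_n)\ge n^{1/2-\varepsilon}$.
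\item Over every other field, including $\R$, we have $\pdeg^\F(f_n)=O(\log n)$. If the characteristic is a prime $\ell\notin H$, we also have $\pdeg^\F(f_n)=O(\ell)$.
\end{enumerate}
The implied constants and the threshold on $n$ depend only on $H$ and $\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:easy}
Let $E$ be a finite set of primes and let $\varepsilon>0$. There is an explicit family $(f_n)$ such that the following hold for all large enough $n$.
\begin{enumerate}
\item If the characteristic of $\F$ lies in $E$, then $\pdeg^\F(f_n)=O(1)$.
\item Over every other field, including $\R$, we have $\pdeg^\F(f_n)\ge n^{1/2-\varepsilon}$.
\end{enumerate}
The implied constant and the threshold on $n$ depend only on $E$ and $\varepsilon$.
\end{theorem}

Letting the parameters grow slowly gives a complete answer to Question~\ref{qn:main} for polylogarithmic probabilistic degree: nothing follows.

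\begin{corollary}\label{cor:any}
Let $E$ be any set of characteristics (primes or $0$). There is a family $(f_n)$ such that for each fixed field $\F$, we have $\pdeg^\F(f_n)=O(\log^2 n)$ if the characteristic of $\F$ lies in $E$, and $\pdeg^\F(f_n)\ge n^{1/2-o(1)}$ otherwise.
\end{corollary}

Our upper bounds can also be realized by very shallow circuits. This yields two separations which, to our knowledge, are new.

\begin{corollary}\label{cor:circuits}
Let $p$ be a prime and let $\varepsilon>0$. There is an explicit family with real probabilistic degree $O(\log n)$ that has depth-three $\AC^0[\ell]$ circuits of size $O(n)$ for every prime $\ell\neq p$, but needs depth-$d$ $\AC^0[p]$ circuits of size $2^{\Omega(n^{(1/2-\varepsilon)/d})}$. In particular,
\[
\AC^0[2]\cap\AC^0[3]\not\subseteq\AC^0[5].
\]
\end{corollary}

\begin{corollary}\label{cor:all}
There is an explicit family that lies in $\AC^0[\ell]$ for every integer $\ell\ge2$ and has real probabilistic degree $O(\log^2 n)$, but needs $\AC^0$ circuits of size $2^{n^{1/(2d)-o(1)}}$ at every fixed depth $d$. In particular,
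\[
\bigcap_{\ell\ge2}\AC^0[\ell]\neq\AC^0.
\]
\end{corollary}

\begin{remark}
The gap in Theorem~\ref{thm:hard} is of the largest possible order. By~\cite{SV}, a function of real probabilistic degree $d$ depends on at most $2^{d^{3+o(1)}}$ variables, and this bounds its degree over every field.

The results have two limitations. First, our lower bounds approach $\sqrt n$ but do not pass it. We know of no $\omega(\sqrt n)$ lower bound for any function in $\mathsf{NP}$, although Viola~\cite{Viola} proved nearly linear bounds in $\mathsf{E}^{\mathsf{NP}}$. Second, our hard distributions are supported on an exponentially small part of the cube. We do not know whether similar separations hold for approximation under the uniform distribution.
\end{remark}

\subsection{Proof Outline}

All our examples are built from recursive majority on a complete $m$-ary tree, with a restriction on how close each vote must be. The one behind Theorem~\ref{thm:hard} is the easiest to describe. Let $q$ be a large constant power of $p$ and let $m=25q^2$. Call an input \emph{valid} if the majority wins by exactly $q$ votes at every node. The function accepts an input if it is valid and the value at the root is $1$. With $h$ levels there are $n=m^h$ variables.

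\paragraph{The Upper Bound.}
Suppose that we can divide by $q$. On valid inputs, the value of a node is then an affine function of the values of its children, and hence of the leaves. So we only have to test validity. We write down a constant-degree test for each node, applied to the affine forms of its children.

On an invalid input, these forms need not be Boolean, and most of the tests may be meaningless. But at a \emph{lowest} node where the restriction fails, the forms of the children are still correct, and the test detects the failure. It is therefore enough to check that all the tests vanish. In positive characteristic this is Razborov's construction. Over the reals we use a weighted form of the sampling argument of Beigel, Reingold and Spielman~\cite{BRS} and Tarui~\cite{Tarui}.

Evaluating a tree by one linear form under a promise at each node is familiar from the study of unambiguous alternation~\cite{NR,ST}. The test at a lowest failure is what lets us turn the promise problem into a total function.

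\paragraph{The Lower Bound.}
In characteristic $p$, one node costs a factor of about $q$ in degree, by the robust Heged\H{u}s lemma~\cite{Sri}. We need these costs to multiply over $h$ levels. Probabilistic degree does not come with a general composition theorem, so we prove a statement that is stronger than a degree bound and can be carried through an induction.

We give each node of height $j$ the weight $q^j$, and pass from the algebra of functions on valid inputs to its associated graded algebra. The value of the root becomes an element $y$ with $y^2=0$. Subtracting a polynomial of degree less than $q^h$ from the root does not change $y$. Hence such a polynomial must make at least as many errors as the rank of multiplication by $y$.

This is a version of Smolensky's dimension argument~\cite{Smo87,Smo93}. The formulation through a square-zero leading operator, and the use of its Jordan decomposition in tensor products, appear in recent work of Li~\cite{Li}. That work builds on the paper of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{CHLLTV}, and both papers study XORs of functions on disjoint blocks. Our contribution is to carry the rank through an unbounded number of gates, each of which discards most of its possible inputs.

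Let $\rho$ be the rank divided by its maximum possible value. Going up one level, the $m$ children behave algebraically like about $\rho m$ independent Boolean variables. The gate forces all elementary symmetric polynomials in these variables to vanish modulo the new root. On $k$ variables, such relations leave a fraction of about $\sqrt{2/(\pi k)}$ of the dimension. Comparing with the number of valid inputs gives, roughly,
\[
2-\rho_{\mathrm{new}}\le \frac{1+O(q^2/m)}{\sqrt{\rho}}.
\]
Near $\rho=1$, this inequality \emph{halves} the previous loss $1-\rho$ before adding a small new one. Consequently $\rho$ stays above $3/4$ at every height. For Theorem~\ref{thm:easy}, we apply the same argument to a gate whose allowed margins form an arithmetic progression.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are to base $2$ unless another base is shown. The Hamming weight of $a$ is $|a|$, and $\Maj(a)=1$ exactly when $a$ has more ones than zeros. The $j$th elementary symmetric polynomial is $e_j$, with $e_0=1$. On Boolean inputs, $e_j(a)=\binom{|a|}{j}$. Random objects are written in bold.

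\paragraph{Circuits.}
An $\AC^0[\ell]$ circuit has AND, OR and $\MOD_\ell$ gates of unbounded fan-in, together with constants and negations. A $\MOD_\ell$ gate outputs $1$ when the sum of its inputs is not divisible by $\ell$. Size is the number of gates, and negations do not count towards the depth.

\begin{theorem}[\cite{Razborov,Smo87}]\label{thm:RS}
For any prime $p$, a function with an $\AC^0[p]$ circuit of size $S$ and depth $d$ satisfies $\pdeg^{\F_p}(f)\le(p\lceil\log(3S)\rceil)^d$.
\end{theorem}

\paragraph{Binomial estimates.}
Put $\gamma(k)=2^{-k}\binom{k}{\lfloor k/2\rfloor}$. This sequence is non-increasing, and $\gamma(k)\sim\sqrt{2/(\pi k)}$.

\begin{fact}\label{fac:binom}
\begin{enumerate}
\item If $0\le z\le m$ and $z\equiv m\pmod 2$, then $\binom{m}{(m+z)/2}\ge\bigl(1-\frac{z^2}{2m}\bigr)2^m\gamma(m)$.
\item There is an absolute constant $m_0$ such that for all $m\ge m_0$ and $\rho\in[3/4,1]$, a random variable $\bm k\sim\Bin(m,\rho)$ satisfies $\E[\gamma(\bm k)]\le1.17\,\gamma(m)$.
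\end{enumerate}
\end{fact}

\begin{proof}
Replacing $z$ by $z+2$ multiplies the binomial coefficient by $1-u_z$, where
\[
u_z=\frac{2z+2}{m+z+2}\le\frac{(z+2)^2-z^2}{2m}.
\]
The first item follows from $\prod(1-u_z)\ge1-\sum u_z$. For the second, Hoeffding's inequality gives $\Pr[\bm k<0.74m]\le e^{-m/5000}$. Hence
\[
\E[\gamma(\bm k)]\le\gamma(\lceil0.74m\rceil)+e^{-m/5000}=(0.74^{-1/2}+o(1))\gamma(m),
\]
and $0.74^{-1/2}<1.17$.
\end{proof}

\paragraph{The functions.}
A \emph{gate} is a pair $(m,Z)$, where $m\ge2$ and $Z\subseteq[m]$ is a non-empty set of integers with the same parity as $m$. The \emph{margin} of $a\in\{0,1\}^m$ is the absolute value of $2|a|-m$. We call $a$ \emph{legal} if its margin lies in $Z$.

\begin{definition}[Checked majority]
Write $x\in\{0,1\}^{m^h}$ on the leaves of the complete $m$-ary tree of height $h$, where leaves have height $0$. The \emph{label} $g_v(x)$ of a leaf $v$ is its input bit. The label of an internal node is $\Maj$ of the labels of its children. An internal node is \emph{legal} if the labels of its children form a legal string, and $x$ is \emph{valid} if every internal node is legal. We set $\CM_{m,Z,h}(x)=1$ if $x$ is valid and $g_\rt(x)=1$, and $\CM_{m,Z,h}(x)=0$ otherwise.
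\end{definition}

Let $X_h$ be the set of valid inputs. Complementing a valid input keeps it valid and flips every label. So each root label occurs on $N_h:=|X_h|/2$ valid inputs, and
\begin{equation}\label{eq:count}
N_0=1,\qquad N_{h+1}=N_h^m\sum_{z\in Z}\binom{m}{(m+z)/2}.
\end{equation}

\section{The Lower Bound}

The lower bound applies to any gate that satisfies enough relations of the following form.

\begin{definition}\label{def:red}
Let $\sigma$ and $D$ be positive integers. A gate $(m,Z)$ is \emph{$(\sigma,D)$-reducible} over $\F$ if for every $j\ge\sigma$ there are $\alpha_i,\beta_i\in\F$ such that every legal $a$ satisfies
\begin{equation}\label{eq:red}
e_j(a)=\sum_{0\le i<j}\alpha_i\,e_i(a)+\Maj(a)\sum_{0\le i\le j-D}\beta_i\,e_i(a).
\end{equation}
\end{definition}

\begin{lemma}[Composition]\label{lem:lbd}
Let $(m,Z)$ be $(\sigma,D)$-reducible over $\F$. Assume that $m\ge m_0$, that $\max Z\le\sqrt m/5$, and that $\sigma\le1.03|Z|$. Then for every $h\ge0$, any polynomial over $\F$ of degree less than $D^h$ disagrees with $\CM_{m,Z,h}$ on at least a $3/8$ fraction of the valid inputs. Consequently,
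\[
\pdeg^\F(\CM_{m,Z,h})\ge D^h.
\]
\end{lemma}

The proof has two steps. We first bound the number of errors by a rank, and then track that rank through one level of the tree. The gate, the field and $D$ are fixed throughout.

\subsection{From errors to rank}

Give each node of height $j$ the weight $D^j$. Let $R_h$ be the algebra of all functions $X_h\to\F$. For an integer $a$, let $R_h^{\le a}$ be the span of the products $\prod_{v\in S}g_v$, where $S$ ranges over the sets of nodes of total weight at most $a$.

Since $g_v^2=g_v$, we have $R_h^{\le a}R_h^{\le b}\subseteq R_h^{\le a+b}$. Since leaves have weight $1$, the space $R_h^{\le a}$ contains every polynomial of degree at most $a$ in the input variables. In particular it is all of $R_h$ for large $a$. The associated graded algebra
\[
A_h=\bigoplus_{a\ge0}R_h^{\le a}/R_h^{\le a-1}
\]
is commutative and has dimension $2N_h$.

For a node $v$ of height $j$, let $y_v$ be the class of $g_v$ in degree $D^j$. The degree-$a$ part of $A_h$ is spanned by the classes of products of weight exactly $a$, so the elements $y_v$ generate $A_h$. The identity $g_v^2=g_v$ gives $y_v^2=0$. Define
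\[
\rho_h=\frac{\dim(y_\rt A_h)}{N_h}.
\]
A square-zero operator has rank at most half the dimension, so $\rho_h\le1$. Also $A_0=\F[y]/(y^2)$, so $\rho_0=1$.

\begin{claim}\label{clm:errors}
A polynomial $P$ of degree less than $D^h$ disagrees with $\CM_{m,Z,h}$ on at least $\rho_hN_h$ points of $X_h$.
\end{claim}

\begin{proof}
On $X_h$ the function $\CM_{m,Z,h}$ equals $g_\rt$. Put $u=g_\rt-P\in R_h$. Then $u\in R_h^{\le D^h}$, and its class in degree $D^h$ is $y_\rt$.

Let $r=\rho_hN_h$. Choose homogeneous $b_1,\ldots,b_r\in A_h$ such that the elements $y_\rt b_i$ are linearly independent. Let $d_i$ be the degree of $b_i$, and let $\tilde b_i\in R_h^{\le d_i}$ represent it. The function $u\tilde b_i$ has class $y_\rt b_i$ in degree $d_i+D^h$.

These $r$ functions are linearly independent. Indeed, given a non-trivial linear relation among them, take the largest $d_i$ that occurs with a non-zero coefficient. Passing to degree $d_i+D^h$ of $A_h$ gives a non-trivial relation among the $y_\rt b_i$. All $r$ functions vanish wherever $u$ does, so $u$ is non-zero at $r$ or more points.
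\end{proof}

\subsection{Passing through one gate}

Let $\Lambda_k=\F[y_1,\ldots,y_k]/(y_1^2,\ldots,y_k^2)$. We use the following estimate, which rests on a standard straightening argument. A proof is given in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:ballot}
Over any field, and for all $k\ge0$ and $\sigma\ge1$,
\[
\dim\Lambda_k/(e_j:j\ge\sigma)\le\sigma\,2^k\gamma(k).
\]
\end{lemma}

\begin{claim}\label{clm:step}
If the gate is $(\sigma,D)$-reducible and $\bm k\sim\Bin(m,\rho_h)$, then
\[
(2-\rho_{h+1})N_{h+1}\le\sigma\,(2N_h)^m\,\E[\gamma(\bm k)].
\]
\end{claim}

\begin{proof}
The left side is the dimension of
\[
B=A_{h+1}/y_\rt A_{h+1}.
\]
We bound it by presenting $B$ as a quotient of $A_h^{\otimes m}$.

Restricting a valid input to the $i$th subtree of the root gives a map $X_{h+1}\to X_h$. Pulling functions back along this map is an algebra homomorphism that sends $R_h^{\le a}$ into $R_{h+1}^{\le a}$. It therefore induces a homomorphism $A_h\to A_{h+1}$, which takes each $y_v$ to the generator of the corresponding node in the $i$th subtree. Multiplying these $m$ homomorphisms, and then passing to the quotient, gives
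\[
\phi:A_h^{\otimes m}\longrightarrow B.
\]
The image of $\phi$ contains the generator of every node other than the root, and the generator of the root is zero in $B$. Thus $\phi$ is onto.

Let $y_i\in A_h^{\otimes m}$ be the generator of the root in the $i$th tensor factor. We show that
\begin{equation}\label{eq:kernel}
\phi(e_j(y_1,\ldots,y_m))=0\qquad\text{for all }j\ge\sigma.
\end{equation}
Write $\Delta=D^h$, and let $g=(g_1,\ldots,g_m)$ be the labels of the children of the root. These form a legal string at every point of $X_{h+1}$, so \eqref{eq:red} gives an identity in $R_{h+1}$:
\[
e_j(g)=\sum_{i<j}\alpha_ie_i(g)+\sum_{i\le j-D}\beta_i\,g_\rt\,e_i(g).
\]
Each $g_i$ has weight $\Delta$, and $g_\rt$ has weight $D\Delta$. So all terms lie in $R_{h+1}^{\le j\Delta}$, and we can take their classes in degree $j\Delta$. The left side becomes the image of $e_j(y_1,\ldots,y_m)$ in $A_{h+1}$. The first sum on the right vanishes. In the second sum only the term $i=j-D$ can survive, and it is a multiple of $y_\rt$. This proves \eqref{eq:kernel}, and so
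\[
\dim B\le\dim A_h^{\otimes m}/(e_j(y_1,\ldots,y_m):j\ge\sigma).
\]

To estimate the right side, we only need the structure of $A_h^{\otimes m}$ as a module over $\Lambda_m$. Put $N=N_h$ and $r=\rho_hN$. Multiplication by the root generator on $A_h$ is a square-zero operator of rank $r$. It has $r$ Jordan blocks of size two, each a copy of $\Lambda_1$, and $2N-2r$ blocks of size one, on which it acts as zero.

Choose one block in each of the $m$ factors, and let $K\subseteq[m]$ be the set of factors in which the chosen block has size two. The tensor product of these blocks is a copy of $\Lambda_{|K|}$ in the variables $(y_i)_{i\in K}$, on which the other $y_i$ act as zero. In particular, $e_j(y_1,\ldots,y_m)$ acts on it as $e_j((y_i)_{i\in K})$. The module $A_h^{\otimes m}$ is the direct sum of all these tensor products, and each $K$ occurs $r^{|K|}(2N-2r)^{m-|K|}$ times. Applying Lemma~\ref{lem:ballot} to each summand gives
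\begin{align*}
\dim B&\le\sum_{K\subseteq[m]}r^{|K|}(2N-2r)^{m-|K|}\cdot\sigma\,2^{|K|}\gamma(|K|)\\
&=\sigma(2N)^m\sum_{K\subseteq[m]}\rho_h^{|K|}(1-\rho_h)^{m-|K|}\gamma(|K|).
\end{align*}
The last sum is $\E[\gamma(\bm k)]$.
\end{proof}

\subsection{Finishing the proof of Lemma~\ref{lem:lbd}}

We show by induction that $\rho_h\ge3/4$ for all $h$. We have already seen that $\rho_0=1$. Every $z\in Z$ satisfies $z^2/(2m)\le0.02$, so \eqref{eq:count} and Fact~\ref{fac:binom} give
\[
N_{h+1}\ge0.98\,|Z|\,(2N_h)^m\gamma(m).
\]
If $\rho_h\ge3/4$, then Claim~\ref{clm:step} and the second item of Fact~\ref{fac:binom} imply
\[
2-\rho_{h+1}\le\frac{\sigma}{|Z|}\cdot\frac{1.17}{0.98}\le\frac{1.03\cdot1.17}{0.98}<\frac54.
\]
This completes the induction.

By Claim~\ref{clm:errors}, every polynomial of degree less than $D^h$ errs on at least $3N_h/4=3|X_h|/8$ valid inputs. A probabilistic polynomial with error $1/3$ has some member of its support that errs on at most $|X_h|/3$ of them. Since $3/8>1/3$, the lemma follows.\qed

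\subsection{Two families of gates}

We now give the gates to which Lemma~\ref{lem:lbd} will be applied.

\begin{lemma}\label{lem:gates}
\begin{enumerate}
\item Let $q$ be a power of a prime $p$. Put $m=25q^2$ and $Z=\{q\}$. If $m\ge m_0$, then $\pdeg^\F(\CM_{m,Z,h})\ge q^h$ over every field of characteristic $p$.
\item Let $M$ and $D$ be positive integers. Put $m=(400MD+1)^2$ and $Z=\{1+2Mi:0\le i<40D\}$. If $m\ge m_0$, then $\pdeg^\F(\CM_{m,Z,h})\ge D^h$ over every field in which $M\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the elements of $Z$ have the parity of $m$, and $\max Z\le\sqrt m/5$. It remains to check reducibility.

For the first gate, the legal strings have weight $k=(m-q)/2$ or $k+q$. On legal strings, therefore,
\[
e_j(a)=\binom kj+\Maj(a)\left(\binom{k+q}{j}-\binom kj\right).
\]
For $j\ge q$ this has the form \eqref{eq:red} with $D=q$. For $1\le j<q$ the expression in parentheses is zero, because $(1+t)^{k+q}=(1+t)^k(1+t^q)$ in characteristic $p$. So the gate is $(1,q)$-reducible, and Lemma~\ref{lem:lbd} applies.

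For the second gate, put $s=|Z|=40D$. The weights of the legal strings with majority $0$ form an arithmetic progression with $s$ terms and difference $M$. The same holds for majority $1$. For any such progression $t_0<\cdots<t_{s-1}$, the Vandermonde formula gives the integer identity
\[
\det\left[\binom{t_a}{i}\right]_{0\le a,i<s}=\frac{\prod_{a<b}(t_b-t_a)}{\prod_{i<s}i!}=M^{s(s-1)/2}.
\]
This is non-zero in $\F$. Hence every $\F$-valued function on either progression is a linear combination of the functions $\binom ti$ with $i<s$.

Now let $j\ge s+D-1$. Choose $\alpha_0,\ldots,\alpha_{s-1}$ so that $\sum_i\alpha_i\binom ti$ agrees with $\binom tj$ on the first progression. Choose $\beta_0,\ldots,\beta_{s-1}$ so that $\sum_i\beta_i\binom ti$ agrees with $\binom tj-\sum_i\alpha_i\binom ti$ on the second. Since $s-1\le j-D$, this gives \eqref{eq:red}. The gate is thus $(s+D-1,D)$-reducible. As $s+D-1\le1.025s$, Lemma~\ref{lem:lbd} applies again.
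\end{proof}

\section{The Upper Bound}

Let $z_0=\min Z$. We call a gate $(m,Z)$ \emph{linear over $\F$} if $z_0\neq0$ in $\F$ and, for every $z\in Z$, the integer $(z-z_0)/2$ is zero in $\F$. The first gate of Lemma~\ref{lem:gates} is linear in every characteristic other than $p$. The second is linear in every positive characteristic that divides $M$.

\begin{lemma}\label{lem:ubd}
Let $(m,Z)$ be linear over $\F$. Let $h\ge1$, $n=m^h$ and $0<\delta\le1/3$. Write $f=\CM_{m,Z,h}$. Then
\begin{equation}\label{eq:ubd-any}
\pdeg_\delta^\F(f)=O(m\log n\log(1/\delta)),
\end{equation}
with an absolute implied constant. If $\F$ has characteristic $\ell>0$, then also
\begin{equation}\label{eq:ubd-pos}
\pdeg_\delta^\F(f)\le1+m(\ell-1)\lceil\log(1/\delta)\rceil,
\end{equation}
and $f$ has a depth-three $\AC^0[\ell]$ circuit of size $O(2^mn)$.
\end{lemma}

\paragraph{Construction.}
Define an affine form $L_v$ for each node $v$. At a leaf, $L_v$ is the input variable. At a node with children $u_1,\ldots,u_m$, put
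\[
L_v=\frac1{z_0}\left(L_{u_1}+\cdots+L_{u_m}-\frac{m-z_0}{2}\right),
\]
where the integer $(m-z_0)/2$ is read in $\F$. Let $\chi$ be the multilinear polynomial that equals $1$ on illegal strings in $\{0,1\}^m$ and $0$ on legal ones. For each internal node, define the test
\[
C_v=\chi(L_{u_1},\ldots,L_{u_m}).
\]
It has degree at most $m$. All these polynomials have coefficients in the prime subfield of $\F$.

\paragraph{Analysis.}
Let $a$ be a legal string with margin $z$. The integer $|a|-(m-z_0)/2$ equals $z_0+(z-z_0)/2$ if $\Maj(a)=1$, and $-(z-z_0)/2$ otherwise. In $\F$ it therefore equals $z_0\Maj(a)$. By induction on the height, we get the following.
\begin{enumerate}
\item[(A)] If the subtree rooted at $v$ has no illegal node, then $L_v(x)=g_v(x)$. If $v$ is also internal, then $C_v(x)=0$.
\item[(B)] If $v$ is illegal and no node strictly below it is illegal, then $C_v(x)=1$.
\end{enumerate}
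We call the nodes in (B) \emph{lowest failures}. Every invalid input has at least one. On a valid input, all the tests vanish and $L_\rt(x)=f(x)$.

\paragraph{Positive characteristic.}
Multiply $L_\rt$ by $\lceil\log(1/\delta)\rceil$ independent factors of the form
\[
1-\Bigl(\sum_v\bm r_vC_v\Bigr)^{\ell-1},
\]
where the $\bm r_v\in\F_\ell$ are independent and uniform. On a valid input each factor is $1$. On an invalid input some test is non-zero, so each factor vanishes with probability $1-1/\ell\ge1/2$. This proves \eqref{eq:ubd-pos}.

\paragraph{Arbitrary characteristic.}
Here the non-zero tests might cancel one another, so we isolate a single lowest failure. Put $w(v)=2^{-j}$ for a node of height $j$, and extend $w$ additively to sets. For an integer $i$, let $\bm S_i$ contain each internal node $v$ independently with probability $\min\{1,2^iw(v)\}$. Define
\[
\bm Q=\prod_{-\log n-2\le i\le h}\Bigl(1-\sum_{v\in\bm S_i}C_v\Bigr).
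\]
This has degree $O(m\log n)$ and equals $1$ on every valid input.

Fix an invalid input $x$. Let $T$ be its set of lowest failures, and let $U=\{v:C_v(x)\neq0\}$. By (B), $T\subseteq U$. By (A), each node of $U$ lies in $T$ or is an ancestor of a node in $T$. The weights halve along every path towards the root, so
\[
w(U)\le2w(T).
\]
Since $2^{-h}\le w(U)\le n$, some $i$ in the range of the product satisfies $1/4<2^iw(U)\le1/2$. For this $i$, the probability that $\bm S_i\cap U$ consists of exactly one node, and that this node lies in $T$, is at least
\[
\sum_{v\in T}2^iw(v)\bigl(1-2^iw(U)\bigr)\ge\frac{2^iw(T)}2\ge\frac{2^iw(U)}4>\frac1{16}.
\]
When this happens, $\sum_{v\in\bm S_i}C_v(x)=1$, and so $\bm Q(x)=0$. Multiplying $L_\rt$ by $O(\log(1/\delta))$ independent copies of $\bm Q$ proves \eqref{eq:ubd-any}.

\paragraph{Circuits.}
In characteristic $\ell$, the form $L_v$ is a non-zero multiple of the sum of the leaves below $v$, plus a constant. Hence one $\MOD_\ell$ gate computes the bit $b_v$ indicating that $L_v(x)\neq0$. For each internal node, take a CNF with at most $2^m$ clauses stating that the bits of its children form a legal string. Output the AND of all these clauses and $b_\rt$.

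On a valid input, $b_v=g_v(x)$ for all $v$, and the output is $f(x)$. On an invalid input, the children of a lowest failure have the correct bits, so its CNF rejects. The circuit has depth three and size $O(2^mn)$. This completes the proof of Lemma~\ref{lem:ubd}.\qed

\section{Proofs of the Main Results}

For a gate $(m,Z)$ and $n\ge m$, let $\CM_{m,Z}^{(n)}$ be the $n$-variable function that applies $\CM_{m,Z,h}$ to its first $m^h$ variables, where $h=\lfloor\log_mn\rfloor$. For this value of $h$ and any $D\ge1$,
\begin{equation}\label{eq:exponent}
D^h\ge(n/m)^{\log D/\log m}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
If $H$ is empty, take a constant function. Otherwise, for each $p\in H$, choose a power $q$ of $p$ so large that $25q^2\ge m_0$ and $\log q/\log(25q^2)>1/2-\varepsilon/2$. Assign to $p$ its own block of $n'=\lfloor n/|H|\rfloor$ variables, and apply $\CM_{25q^2,\{q\}}^{(n')}$ to this block. Let $f_n$ be the AND of the resulting $|H|$ functions. It is clearly explicit.

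Suppose that the characteristic is $p\in H$. Fix every other block to an accepted input, which cannot increase the probabilistic degree. The first item of Lemma~\ref{lem:gates} and \eqref{eq:exponent} then give $\pdeg^\F(f_n)\ge n^{1/2-\varepsilon}$ for large $n$.

In any other characteristic, all $|H|$ gates are linear. Apply Lemma~\ref{lem:ubd} to each block with error $1/(3|H|)$, and multiply the polynomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:easy}]
Let $M$ be the product of the primes in $E$. Take the second gate of Lemma~\ref{lem:gates}, with $D$ so large that $m\ge m_0$ and $\log D/\log m>1/2-\varepsilon/2$. Put $f_n=\CM_{m,Z}^{(n)}$.

If the characteristic lies in $E$, the gate is linear and \eqref{eq:ubd-pos} gives a constant bound. In every other field $M\neq0$, and the lower bound follows from Lemma~\ref{lem:gates} and \eqref{eq:exponent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
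Fix $k\ge1$ and put $\varepsilon=1/k$. If $0\in E$, apply Theorem~\ref{thm:hard} to the primes $p\le k$ outside $E$. If $0\notin E$, apply Theorem~\ref{thm:easy} to the primes $p\le k$ in $E$. Either way we obtain a family $(f_n^{[k]})$ and constants $c_k,n_k$ with the following property. For $n\ge n_k$, in characteristic $0$ or at most $k$, the probabilistic degree is at most $c_k\log n$ if the characteristic lies in $E$, and at least $n^{1/2-1/k}$ otherwise.

For large $n$, let $k(n)$ be the largest $k\le n$ with $c_k\le\log n$ and $n_k\le n$. Then $k(n)\to\infty$, and we take $f_n=f_n^{[k(n)]}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
Take the family of Theorem~\ref{thm:hard} with $H=\{p\}$. Its gate has constant fan-in and is linear in every characteristic other than $p$, so Lemma~\ref{lem:ubd} gives the upper bounds. By Theorem~\ref{thm:RS}, a depth-$d$ $\AC^0[p]$ circuit of size $S$ for this family satisfies $\log S\ge n^{(1/2-\varepsilon)/d}/p-3$.
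\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
For large $n$, let $p=p(n)$ be the largest prime with $25p^2\le\log n$. Put $m=25p^2$ and $f_n=\CM_{m,\{p\}}^{(n)}$. This family is explicit, and $p(n)\to\infty$.

Every fixed prime $\ell$ differs from $p(n)$ for large $n$, so Lemma~\ref{lem:ubd} gives $\AC^0[\ell]$ circuits of size $O(2^mn)=O(n^2)$. If $\ell$ is composite, use a prime factor $\ell'$ of $\ell$, and simulate each $\MOD_{\ell'}$ gate by repeating its inputs $\ell/\ell'$ times. Over the reals, \eqref{eq:ubd-any} gives degree $O(\log^2n)$.

On the other hand, Lemma~\ref{lem:gates} and \eqref{eq:exponent} give $\pdeg^{\F_p}(f_n)\ge n^{1/2-o(1)}$. An $\AC^0$ circuit is also an $\AC^0[p]$ circuit. So Theorem~\ref{thm:RS} shows that at depth $d$ its size $S$ satisfies
\[
\log S\ge n^{(1/2-o(1))/d}/p-3=n^{1/(2d)-o(1)}.\qedhere
\]
\end{proof}

\appendix

\section{Proof of the dimension estimate (Lemma~\ref{lem:ballot})}\label{sec:app}

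The argument follows the known description of the standard monomials of a slice of the cube~\cite{HR}; see also~\cite{Wilson}.

For $J\subseteq[k]$, write $y_J=\prod_{i\in J}y_i$. Call $J$ a \emph{ballot set} if $|J\cap[i]|\le i/2$ for every $i\in[k]$. By the reflection principle, there are $\binom{k}{\lfloor k/2\rfloor}=2^k\gamma(k)$ ballot sets. Let $I=(e_1,e_2,\ldots)\subseteq\Lambda_k$. We first show that the monomials of ballot sets span $\Lambda_k/I$.

Suppose that $J$ is not a ballot set, and take the least $i$ at which the condition fails. Then $i=2\tau-1$ for some $\tau\ge1$, and $J_0=J\cap[i]$ has exactly $\tau$ elements. Put
\[
V=[i]\setminus J_0,\qquad W=[k]\setminus V.
\]
Thus $|V|=\tau-1$, and $J_0$ consists of the $\tau$ smallest elements of $W$.

Let $t$ be a formal variable. Modulo $I$ we have $\prod_{a\in[k]}(1+y_at)\equiv1$. Multiplying by $\prod_{a\in V}(1-y_at)$ and using $y_a^2=0$ gives
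\[
\prod_{a\in W}(1+y_at)\equiv\prod_{a\in V}(1-y_at)\pmod I.
\]
The right side has degree less than $\tau$ in $t$. Comparing coefficients of $t^\tau$ shows that $e_\tau((y_a)_{a\in W})\in I$.

Multiply this relation by $y_{J\setminus J_0}$. One of the resulting terms is $y_J$. Every other non-zero term is a monomial of the same degree whose indices have a strictly larger sum. Repeating this replacement must terminate, so $y_J$ is congruent modulo $I$ to a combination of ballot monomials of the same degree.

The ideal $I$ is homogeneous. Hence every homogeneous $u\in\Lambda_k$ can be written as
\[
u=b+\sum_{j\ge1}e_ju_j,
\]
where $b$ is a combination of ballot monomials and each $u_j$ is homogeneous of smaller degree. In $\Lambda_k$ we have $e_ie_j=\binom{i+j}{i}e_{i+j}$. Induction on the degree now shows that $\Lambda_k$ is spanned by the elements $e_jy_J$, where $j\ge0$ and $J$ is a ballot set. Modulo $(e_j:j\ge\sigma)$, only those with $j<\sigma$ remain, and there are at most $\sigma2^k\gamma(k)$ of them.\qed

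\end{document}
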